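\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,total={6.5in,8.8in}]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}

\title{Invariant horospherical mean curvature and harmonic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a rank one manifold without conjugate points is asymptotically harmonic if the mean curvature of its horospheres is continuous and invariant under the geodesic flow. This removes all curvature bounds and the reversibility assumption from a theorem of Knieper, Park and Peyerimhoff. In non-positive curvature we obtain a stronger conclusion, in every rank: flow invariance characterizes the products of harmonic manifolds and symmetric spaces. In particular, every asymptotically harmonic Hadamard manifold is harmonic. We also show that all rank one D'Atri spaces without conjugate points are harmonic, and we prove the conjectured classification in dimension three.
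\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

This paper strengthens the rigidity theorems of Knieper, Park and Peyerimhoff \cite{KPP}. Subsection \ref{ss:results} contains the statements, and Subsection \ref{ss:history} relates them and their proofs to earlier work.

\subsection{Results}\label{ss:results}

Manifolds are smooth, connected, complete and of dimension $n\ge2$. Let $(M,g)$ have no conjugate points. For $v\in SM$, let $U(v)$ and $S(v)$ be the unstable and stable solutions of the Riccati equation (see Section \ref{s:back}). The \emph{horospherical mean curvature function} is
$$h(v)=\tr U(v).$$
It is \emph{reversible} if $h(-v)=h(v)$ for all $v$, and $M$ is \emph{asymptotically harmonic} if $h$ is constant. The manifold has \emph{rank one} if $D(v)=U(v)-S(v)$ is invertible for at least one $v$. Let $\Theta(v,t)$ be the volume density in polar coordinates. Then $M$ is \emph{harmonic} if $\Theta(v,t)$ does not depend on $v$, and a \emph{D'Atri space} if $\Theta(-v,t)=\Theta(v,t)$.

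The main theorem of \cite{KPP} (Theorem 4 there) says that a rank one manifold is asymptotically harmonic if $h$ is continuous, reversible and invariant under the geodesic flow, and if $R$ and $\nabla R$ are bounded. Reversibility and both bounds can be dropped.

\begin{thm}\label{t:rankone}
Let $M$ be a rank one manifold without conjugate points. If $h$ is continuous and invariant under the geodesic flow, then $M$ is asymptotically harmonic and real analytic.
\end{thm}

In non-positive curvature, flow invariance alone suffices, and the conclusion improves to harmonicity.

\begin{thm}\label{t:hadamard}
For a Hadamard manifold $X$ the following are equivalent.
\begin{itemize}
\item[(a)] $h$ is invariant under the geodesic flow.
\item[(b)] $X$ is a D'Atri space.
\item[(c)] $X$ is a Riemannian product of harmonic manifolds and symmetric spaces.
\end{itemize}
Moreover, every asymptotically harmonic Hadamard manifold is harmonic, and it is flat or of rank one.
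\end{thm}

No group action and no curvature bound other than $K\le0$ is assumed. Harmonic manifolds are classified in the homogeneous case \cite{He06} and in dimensions at most five \cite{Wa,Ni}, so we obtain the following.

\begin{corollary}
A homogeneous asymptotically harmonic Hadamard manifold is Euclidean, rank one symmetric or a Damek--Ricci space. A Hadamard manifold of dimension at most five with flow invariant $h$ is symmetric.
\end{corollary}

The next result is \cite[Theorem 7]{KPP} without the continuity of $h$ and without the bounds on $R$ and $\nabla R$.

\begin{thm}\label{t:datri}
Every rank one D'Atri space without conjugate points is harmonic.
\end{thm}

Finally, we prove the conjecture stated at the end of \cite{KPP}.

\begin{thm}\label{t:three}
Let $X$ be a simply connected $3$-manifold without conjugate points for which $h$ is continuous, reversible and invariant under the geodesic flow. Then $X$ is homothetic to $\R^3$, $\Hh^2\times\R$ or $\Hh^3$.
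\end{thm}

We do not know whether continuity can be omitted from Theorem \ref{t:rankone}. Nor do we prove that Theorem \ref{t:hadamard}, or its rank one case, extends to all manifolds without conjugate points.

\subsection{History, context and methods}\label{ss:history}

Non-compact simply connected harmonic manifolds are asymptotically harmonic. The converse is recorded as an open problem in \cite{KPP}, and Theorem \ref{t:hadamard} settles it in non-positive curvature. It was known for compact quotients of negative curvature \cite{FL,BFL,BCG}, for homogeneous Einstein spaces \cite{He06}, and in dimension three \cite{HKS,SS,KNP}. For homogeneous spaces, the implication (b)$\Rightarrow$(c) is due to Heber \cite{He95}. Asymptotically harmonic manifolds without compact quotients were studied in \cite{CS,KP} under curvature bounds. Recently Wan \cite{Wan} proved that closed harmonic manifolds are locally symmetric.

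In \cite{KPP}, as in \cite{KP}, the curvature bounds are used to compare Jacobi tensors along asymptotic geodesics. We compare volumes of cones instead, and then apply a parity theorem from real algebraic geometry to the Riccati solutions of constant trace. The algebraic nature of this trace condition was exploited by Kim, Nagy and Park \cite{KNP}. Wan \cite[Section 4]{Wan} uses a closely related characterization of $S(v)$ by determinants on harmonic manifolds. The flow invariance of $\det D$ goes back to \cite{HKS}.

For Theorem \ref{t:hadamard} we prove a Plancherel formula without knowing that $X$ is harmonic. On harmonic manifolds such a formula is due to Biswas, Knieper and Peyerimhoff \cite{BKP}. Our proof follows the usual pattern of a limiting absorption principle. The passage from this formula to harmonicity is modelled on the spectral excess theorem of Fiol and Garriga for distance-regular graphs \cite{FG}.

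\section{Background, concepts and notation}\label{s:back}

All statements can be checked on the universal cover. So $X$ will be simply connected without conjugate points. We put $m=n-1$ and $\Delta=\ddiv\nabla$, and write $c_v$ for the geodesic of $v\in SX$, $\phi^t$ for the geodesic flow, $\pi$ for the footpoint map, $d_p=d(p,\cdot)$ and $b_v=\lim_{t\to\infty}(d_{c_v(t)}-t)$.

\subsection{Jacobi tensors and the Riccati equation}

For the standard facts in this subsection see \cite{Es} and \cite[Section 2]{KPP}. We identify the spaces $\dot c_v(t)^\perp$ by parallel transport. Let $A_v$ be the Jacobi tensor with $A_v(0)=0$ and $A_v'(0)=I$. Then $\Theta(v,t)=\det A_v(t)=\Theta(-\phi^tv,t)$.

Let $S_r(v)$ and $U_r(v)=-S_r(-v)$ be the derivatives at $0$ of the Jacobi tensors that equal $I$ at $0$ and vanish at $r$ and $-r$, respectively. They are symmetric, and as $r\to\infty$ we have $S_r\uparrow S$ and $U_r\downarrow U$, with $S\le U$. In particular $h$ is locally bounded and upper semicontinuous. Along $c_v$, both $S$ and $U$ solve
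\begin{equation}\label{ric}
V'+V^2+R_v=0 ,
\end{equation}
where $R_v$ is the Jacobi operator. The corresponding Jacobi tensors with value $I$ at $0$ are denoted by $S_v$ and $U_v$.

\emph{Solutions of \eqref{ric} are always understood to be symmetric.} If $V$ is a solution on $[0,t]$ and $Y'=VY$, $Y(0)=I$, then
\begin{equation}\label{var}
A_v(t)=Y(t)\int_0^t(Y^*Y)^{-1},\qquad V(0)-S_t(v)=\Big(\int_0^t(Y^*Y)^{-1}\Big)^{-1}.
\end{equation}
Consequently
\begin{equation}\label{extremal}
V(0)\ge S(v)\ \text{ if $V$ exists on }[0,\infty),\qquad V(0)\le U(v)\ \text{ if $V$ exists on }(-\infty,0].
\end{equation}

We have $\Hess d_p=U_{d_p}(\nabla d_p)$, where operators on $v^\perp$ are extended by zero on $v$. If $h$ is continuous, Dini's theorem shows that $U_r\to U$ locally uniformly. Then $U,S,D$ are continuous, $d_{c_v(t)}-t\to b_v$ locally in $C^2$, and
$$\Hess b_v=U(\nabla b_v),\qquad \Delta b_v=h(\nabla b_v).$$

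\subsection{Consequences of flow invariance}

Assume that $h$ is flow invariant. Then $\tr U=h(v)$ and $\tr S=-h(-v)$ are constant along $c_v$. By \eqref{ric} and \eqref{var},
\begin{equation}\label{theta}
\Ric(v,v)=-\tr U(v)^2=-\tr S(v)^2,\qquad \Theta(v,t)\det\big(U(v)-S_t(v)\big)=e^{h(v)t}.
\end{equation}
Minkowski's determinant inequality, applied to \eqref{var} with $Y=U_v$ and $Y=S_v$, gives
\begin{equation}\label{lower}
\Theta(v,t)\ge\Big(\frac m\lambda\sinh\frac{\lambda t}m\Big)^m\qquad\text{for }\lambda=|h(v)|\text{ and }\lambda=|h(-v)|,
\end{equation}
where the right side is $t^m$ if $\lambda=0$. Let $\Omega=\{v\in SX:\det D(v)>0\}$. Note that $\Omega=-\Omega$.

\begin{lemma}\label{l:hyp}
Let $v\in\Omega$. Then $h(-v)=h(v)>0$, and $\det D$ is constant along $c_v$. With $h=h(v)$ and $\rho=\det D(v)/(2h)^{m-1}$ we have, for $t\ge0$,
$$\|S_v(t)\|,\ \|U_v(t)^{-1}\|\le\sqrt{2h/\rho}\;e^{-\rho t/2}.$$
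\end{lemma}

\begin{proof}
Constancy of the Wronskian gives $S_v(t)^*D(\phi^tv)U_v(t)=D(v)$. Hence
$$\det D(\phi^tv)=e^{(h(-v)-h(v))t}\det D(v).$$
The left side is bounded on $\R$, because $D\ge0$ has constant trace. This proves the first assertions, and $\rho\le D\le2h$ along $c_v$. From $D'=S^2-U^2$ we compute
$$(U_v^*DU_v)'=U_v^*D^2U_v\ge\rho\,U_v^*DU_v,\qquad (S_v^*DS_v)'=-S_v^*D^2S_v\le-\rho\,S_v^*DS_v .$$
Integration gives the estimates.
\end{proof}

The same proof applies to the restrictions of $U$ and $S$ to a parallel $R_v$-invariant subbundle on which they have constant traces and $D>0$.

Now let $h$ also be continuous, so that $\Omega$ is open. For open $O\subset S_pX$ consider the cone $C(O)=\{c_w(t):w\in O,\ t>0\}$, and put
$$\gamma(O)=\limsup_{r\to\infty}\frac1r\log\vol\big(C(O)\cap B(p,r)\big),\qquad \gamma(v)=\inf_{O\ni v}\gamma(O).$$
Since $\Theta(w,t)\le e^{h(w)t}/\det D(w)$ by \eqref{theta}, the bound \eqref{lower} yields
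\begin{equation}\label{gamma}
\gamma(v)\ge|h(\pm v)|\quad\text{for all }v,\qquad \gamma(v)=h(v)\quad\text{for }v\in\Omega .
\end{equation}

\section{Rank one manifolds with flow invariant horospherical mean curvature}

In this section $h$ is continuous and flow invariant. The proof of Theorem \ref{t:rankone} has four steps.
\begin{description}
\item[Step 1] Rays that are nearly asymptotic to a rank one ray end up in a cone around it.
\item[Step 2] $h$ is locally constant on $\Omega$.
\item[Step 3] An open set on which $h$ is constant produces Riccati solutions of constant trace in all directions.
\item[Step 4] $h$ is globally constant.
\end{description}

\subsection{Step 1: Cones around rank one rays}

\begin{lemma}\label{l:cone}
Let $v\in\Omega$, $p=\pi(v)$, $q\in X$ and $w=-\nabla b_v(q)$. Then $v=-\nabla b_w(p)$. For each open $O\subset S_pX$ containing $v$ there are a neighbourhood $W\subset SX$ of $w$ and $T>0$ such that $c_{w'}([T,\infty))\subset C(O)$ for all $w'\in W$. In particular $\gamma(w')\le\gamma(O)$ for all $w'\in W$.
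\end{lemma}

\begin{proof}
Let $\omega(y)\in S_pX$ be the direction from $p$ to $y$, so that $\|d\omega_y\|=\|A_{\omega(y)}(d_p(y))^{-1}\|$. By \eqref{var}, $A_u(t)^{-1}=(U(u)-S_t(u))U_u(t)^{-1}$. So Lemma \ref{l:hyp} provides $\epsilon_0,\rho,C>0$ with
$$\|d\omega_y\|\le Ce^{-\rho d_p(y)/2}\qquad\text{if }\angle(v,\omega(y))\le3\epsilon_0\text{ and }d_p(y)\ge1 .$$
A unit speed geodesic $c$ starting in $B(q,1)$ satisfies $d_p(c(t))\ge t-d(p,q)-1$. Given $\epsilon\le\epsilon_0$, we can therefore choose $T$ such that, for all these geodesics, the following holds:
\begin{quote}
if $\angle(v,\omega(c(t_0)))\le2\epsilon$ for some $t_0\ge T$, then the curve $\omega\circ c|_{[T,\infty)}$ has length less than $\epsilon$.
\end{quote}
Apply this to the geodesics from $q$ through $c_v(r)$. Their initial vectors tend to $w$ as $r\to\infty$, so $\angle(v,\omega(c_w(t)))\le\epsilon$ for all $t\ge T$. Thus $\omega(c_w(t))\to v$, which means $v=-\nabla b_w(p)$.

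For $w'$ near $w$ we have $\angle(v,\omega(c_{w'}(T)))<2\epsilon$, and hence $\angle(v,\omega(c_{w'}(t)))<3\epsilon$ for all $t\ge T$. For small $\epsilon$ this gives the inclusion. The bound on $\gamma(w')$ follows from it.
\end{proof}

\subsection{Step 2: $h$ is locally constant on $\Omega$}

If $v$ and $w=-\nabla b_v(q)$ both lie in $\Omega$, then \eqref{gamma} and Lemma \ref{l:cone} give $h(w)\le h(v)$. The relation between $v$ and $w$ is symmetric by the same lemma, so
\begin{equation}\label{leaf}
h(w)=h(v).
\end{equation}

Fix $v\in\Omega$ with footpoint $p$, and $\rho>0$ with $D(v)\ge\rho$. For $v'$ near $v$ let $f=b_{v'}+b_{-v}$. The Hessians of all Busemann functions are uniformly bounded on $B(p,1)$. Hence, if $\delta$ is small and $v'$ is close to $v$, the fields $-\nabla b_{v'}$ and $\nabla b_{-v}$ are close to $v$ on $\bar B(p,\delta)$. In particular they take values in $\Omega$, and $\Hess f$ is close to $D(v)$.

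So $f''\ge\rho/2$ along the radii of the disc $\Sigma=\exp_p\{a\in v^\perp:|a|\le\delta\}$. Since $\nabla f(p)\to0$ as $v'\to v$, the function $f|_\Sigma$ has an interior minimum $z$ for $v'$ close enough to $v$. At $z$, the vector $\nabla f$ is orthogonal to $\Sigma$. It is also orthogonal to $\nabla b_{-v}-\nabla b_{v'}$, which is transversal to $\Sigma$. Thus $\nabla f(z)=0$. With $w=-\nabla b_{v'}(z)=\nabla b_{-v}(z)$, equation \eqref{leaf} and Lemma \ref{l:hyp} give
$$h(v')=h(w)=h(-w)=h(-v)=h(v).$$

\subsection{Step 3: Riccati solutions of constant trace}

We use the following theorem \cite[Proposition 2.3.2]{AK}; see also \cite{PS}. \emph{For a polynomial map from a real algebraic set to an irreducible real algebraic set $Y$, the parity of the Euler characteristic of the fibres is constant outside a proper algebraic subset of $Y$.} We take for $Y$ a sphere. If the fibres over a non-empty open set are single points, it follows that the fibres over a dense set are non-empty.

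\begin{proposition}\label{p:alg}
Let $h=h_0$ be constant on a non-empty open flow invariant set $\OO\subset SX$, and let $X_0=\pi(\OO)$.
\begin{itemize}
\item[(a)] The metric is real analytic on $X_0$.
\item[(b)] Along every geodesic arc in $X_0$, bounded or not, \eqref{ric} has a solution of constant trace $h_0$.
\item[(c)] If $X_0=X$ and $S_pX$ meets $\Omega\cap\OO\cap(-\OO)$, then $\Omega\cap S_pX$ is dense in $S_pX$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $p\in X_0$ and $N=n(n+1)/2$. Choose $v_1,\dots,v_N\in\OO\cap S_pX$ such that $v_1,\dots,v_n$ is a basis of $T_pX$ and the $v_\alpha\otimes v_\alpha$ form a basis of the symmetric tensors. Near $p$, the functions $b_\alpha=b_{-v_\alpha}$ satisfy $\Delta b_\alpha=h_0$, so they are smooth. Use $b_1,\dots,b_n$ as coordinates. The $N$ linear equations
\begin{equation}\label{eik}
g^{ij}\,\partial_ib_\alpha\,\partial_jb_\alpha=1
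\end{equation}
determine $g^{ij}$ near $p$ as rational functions $G^{ij}(\partial b)$ of the first derivatives of $b=(b_\alpha)$. In these coordinates $\Delta=g^{ij}\partial_i\partial_j+h_0\sum_k\partial_k$. Hence $b$ solves the analytic elliptic system
$$G^{ij}(\partial b)\,\partial_i\partial_jb_\alpha+h_0\sum_k\partial_kb_\alpha=h_0 .$$
Smooth solutions of such systems are analytic \cite{Mo}, so $g$ is analytic in these charts. The transition maps are isometries of analytic metrics and are therefore analytic.

(b) Fix $p\in X_0$. For $u\in S_pX$ and a symmetric endomorphism $V$ of $T_pX$ with $Vu=0$, let $V(t)$ be the local solution of \eqref{ric} along $c_u$ with $V(0)=V$. By \eqref{ric}, every derivative of $\tr V(t)$ at $0$ is a polynomial in $(u,V)$. Let $Z$ be the set of pairs for which $\tr V=h_0$ and all these derivatives vanish. It is a real algebraic set. It is compact, since the first derivative is $-\tr V^2-\Ric(u,u)$.

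Let $(u,V)\in Z$. By (a), $\tr V(t)=h_0$ as long as $V(t)$ exists and $c_u$ stays in $X_0$. Then $\tr V(t)^2=-\Ric(\dot c_u,\dot c_u)$, so $V(t)$ exists on the whole component of $0$ in $c_u^{-1}(X_0)$.

If $u\in\OO$, this component is $\R$. Then $V\le U(u)$ by \eqref{extremal}, and equality of the traces forces $V=U(u)$. So the fibres of $Z\to S_pX$ over $\OO\cap S_pX$ are single points. By the parity theorem the image is dense, and by compactness it is all of $S_pX$.

(c) Consider the real algebraic set of all $(u,V_+,V_-,z)$ with
$$(u,V_+)\in Z,\qquad(-u,V_-)\in Z,\qquad z\det(V_++V_-+u\otimes u)=1 .$$
Its fibres over $\Omega\cap\OO\cap(-\OO)\cap S_pX$ are single points. So its fibres over a dense set of $u$ are non-empty. As $X_0=X$, both $V_+$ and $-V_-$ extend to solutions along all of $c_u$, and they lie between $S(u)$ and $U(u)$ by \eqref{extremal}. Thus $-D(u)\le V_++V_-\le D(u)$, which implies $\ker D(u)\subset\ker(V_++V_-)$. Since $V_++V_-$ is invertible on $u^\perp$, we get $u\in\Omega$.
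\end{proof}

\subsection{Step 4: $h$ is globally constant}

Let $v\in\Omega$, $p=\pi(v)$ and $h_0=h(v)$. Let $\OO$ be the interior of $\{h=h_0\}$. It is flow invariant and contains $\pm v$ by Step 2. Choose an open neighbourhood $O$ of $v$ that is relatively compact in $\Omega\cap\OO\cap S_pX$. Then $\gamma(O)\le h_0$ and $C(O)\subset X_0=\pi(\OO)$.

Let $q\in X$ be arbitrary, and take $W$ and $T$ from Lemma \ref{l:cone}. For $w'\in W$, \eqref{gamma} gives
$$h(-w')\le\gamma(w')\le h_0 .$$
On the other hand, the geodesic of $-\phi^Tw'$ lies in $X_0$ for all times $\le0$. Proposition \ref{p:alg}(b) and \eqref{extremal} give $h(-w')=h(-\phi^Tw')\ge h_0$. Hence $-W\subset\OO$, and so $q\in X_0$.

Thus $X_0=X$, and $X$ is analytic. By Proposition \ref{p:alg}(b) and \eqref{extremal} again, $h\ge h_0$ on $SX$. Since $v\in\Omega$ was arbitrary, $h=\min h=h_0$ on all of $\Omega$.

By Proposition \ref{p:alg}(c), $\Omega\cap S_pX$ is dense in $S_pX$ for every $p\in\pi(\Omega)$. The set $\pi(\Omega)$ contains the cone $C(\Omega\cap S_pX)$ and is therefore dense in $X$. By continuity $h=h_0$ everywhere. This proves Theorem \ref{t:rankone}. \qed

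\subsection{Dimension three}

\begin{proof}[Proof of Theorem \ref{t:three}]
A simply connected asymptotically harmonic $3$-manifold is flat or hyperbolic \cite[Theorem 1.3]{KNP}. By Theorem \ref{t:rankone} we may thus assume $\det D\equiv0$ and $h\not\equiv0$. Reversibility gives $2h=\tr D\ge0$.

Consider a geodesic with $h>0$. Along it $D=2h\,e_1\otimes e_1$ for an orthonormal frame $e_1,e_2$ of the normal bundle. We have $\tr(U+S)=0$ and, by \eqref{theta}, $\tr(D(U+S))=0$. So, in this frame,
$$U=\begin{pmatrix}h&\beta\\ \beta&0\end{pmatrix},\qquad S=\begin{pmatrix}-h&\beta\\ \beta&0\end{pmatrix}$$
for some function $\beta$. The equation $D'=S^2-U^2$ gives $e_1'=-\beta e_2$ and $e_2'=\beta e_1$. Then \eqref{ric} gives
\begin{equation}\label{R3}
R_v=\begin{pmatrix}-h^2-3\beta^2&-\beta'\\-\beta'&\beta^2\end{pmatrix},\qquad \det R_v=-\beta^2(h^2+3\beta^2)-\beta'^2\le0 .
\end{equation}

Let $\OO$ be the interior of $\{h=0\}$ and $X_0=\pi(\OO)$. Let $p\notin X_0$, and let $k_1\ge k_2\ge k_3$ be the eigenvalues of the curvature operator at $p$. Every $v\in S_pX$ is a limit of vectors with $h>0$, so $\det R_v\le0$. Also $\tr R_v\le0$ by \eqref{theta}. For the eigenvectors of $\Ric$ this means $k_ik_j\le0$ and $k_i+k_j\le0$ for $i\ne j$. It follows that $k_1=k_2=0$, so $\det R_v=0$ on $S_pX$. By \eqref{R3},
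\begin{equation}\label{beta}
\beta=\beta'=0\quad\text{at points outside }X_0 .
\end{equation}

We claim that no geodesic with $h>0$ meets $X_0$. Otherwise let $J$ be a maximal time interval that it spends in $X_0$. By Proposition \ref{p:alg}(b), equation \eqref{ric} has a solution $\left(\begin{smallmatrix}a&\beta+y\\ \beta+y&-a\end{smallmatrix}\right)$ on $J$. Written out, this says
$$a'=a^2+y^2=\tfrac12h^2-2\beta y,\qquad y'=2\beta a ,$$
and hence $a''=h^2a$. If $J=\R$, then $a'\ge a^2$ forces $a=0$, so $y=0$ and $h=0$. So $J$ has a finite endpoint $t_0$. Near it $y$ is bounded, and \eqref{beta} gives $a'=h^2/2+O((t-t_0)^2)$. Thus $a''(t_0)=0$, $a(t_0)=0$ and $a=\frac h2\sinh h(t-t_0)$. Now $a'\ge a^2$ shows that $J$ is bounded, and its other endpoint is a second zero of $a$. This contradiction proves the claim.

So $\pi^{-1}(X_0)\subset\OO$. If $X_0$ were non-empty, flow invariance would give $X_0=X$ and $h\equiv0$. Hence $X_0=\emptyset$. By \eqref{R3}, \eqref{beta} and continuity, $\Ric(v,v)=-h(v)^2$ for all $v$.

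Therefore $(\nabla_v\Ric)(v,v)=0$, and the contracted Bianchi identity shows that the scalar curvature $2k_3$ is a negative constant. We obtain $\Ric=k_3(g-\xi\otimes\xi)$ with a smooth unit vector field $\xi$. As $\langle\xi,v\rangle$ is flow invariant, $\xi$ is a Killing field. Bochner's formula gives $|\nabla\xi|^2=\Ric(\xi,\xi)=0$. So $X$ splits as the product of a line and a plane of curvature $k_3$.
\end{proof}

\section{Rank one D'Atri spaces}\label{s:datri}

Let $X$ be a D'Atri space without conjugate points. It is known that $X$ is real analytic and that $\Theta(\cdot,t)$ is flow invariant; see \cite[Subsection 4.1]{KPP}. Hence $\tr U_t(v)=\partial_t\log\Theta(v,t)$. So $h$ is flow invariant and
\begin{equation}\label{rate}
h(v)=\lim_{t\to\infty}\tfrac1t\log\Theta(v,t).
\end{equation}
The next proof starts from an observation of Nikolayevsky on harmonic manifolds \cite{Ni}.

\begin{lemma}
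The function $h$ is continuous.
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, the determinants of all Jacobi tensors along $c_v$ span a space of dimension at most $N=\binom{2m}m$. This space contains the functions $t\mapsto\Theta(\phi^{-j}v,t+j)=\Theta(v,t+j)$, $t>0$, for $j=0,\dots,N$. So the sequence $x_k=e^{-h(v)k}\Theta(v,k)$ satisfies a linear recurrence of order at most $N$.

By \eqref{rate}, all roots of its minimal recurrence lie in the closed unit disc. Factoring it into first order recurrences gives $|x_k|\le C_Nk^N\max_{j\le N}|x_j|$. Thus
$$\Theta(v,k)\le Ck^Ne^{h(v)k}$$
with $C$ locally uniform in $v$. If $v_j\to v$ and $h(v_j)\to h_0$, we get $\Theta(v,k)\le Ck^Ne^{h_0k}$, so $h(v)\le h_0$. Hence $h$ is lower semicontinuous as well as upper semicontinuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:datri}]
Write $\log(t^{-m}\Theta(v,t))=\sum_ka_k(v)t^k$ for small $t$. Each $a_k$ is flow invariant, and it is a homogeneous polynomial in $v$ whose coefficients are universal polynomials in $R$ and its covariant derivatives. The odd ones vanish.

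\emph{If $a_k$ is bounded on $SX$, it is constant.} Indeed, its Hamiltonian flow on $TX$ commutes with the geodesic flow. So its fibrewise gradient is a Jacobi field along each $c_v$. This field is bounded, because $a_k$ is a bounded polynomial of fixed degree. For $v\in\Omega$, its normal part has the form $U_va+S_va'$ and vanishes by Lemma \ref{l:hyp}, applied to $\pm v$. Now $\Omega$ is open and non-empty, so by analyticity $a_k$ is constant on every fibre of $SX$. By flow invariance it is constant.

The gradient of $p\mapsto\vol B(p,r)$ is a multiple of $\int_{S_pX}\Theta(v,r)\,v\,dv=0$. Hence $\int_{S_pX}\Theta(v,r)\,dv$ does not depend on $p$. It follows that $a_2=-\frac16\Ric(v,v)$ has constant mean over the fibres. It is non-negative by \eqref{theta}, hence bounded, hence constant. So $X$ is Einstein.

Then $a_4=-\frac1{180}\tr R_v^2$ has a sign and constant mean, so $R$ is bounded. On an Einstein manifold this bounds all covariant derivatives of $R$, by elliptic estimates in harmonic coordinates. Thus all $a_k$ are constant, and by analyticity $\Theta(v,t)$ does not depend on $v$.
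\end{proof}

\section{Hadamard manifolds}

We prove Theorem \ref{t:hadamard}. The implication (c)$\Rightarrow$(b) is clear, and (b)$\Rightarrow$(a) was recalled in Section \ref{s:datri}. The rest consists of five steps.
\begin{description}
\item[Step 1] Under (a), each de Rham factor is symmetric or has constant $h>0$.
\item[Step 2] Constant $h>0$ implies rank one and uniformly convex horospheres.
\item[Step 3] The integrals of $e^{-sb_v}$ over large spheres have asymptotics independent of $v$.
\item[Step 4] A Plancherel formula holds.
\item[Step 5] The Plancherel formula implies harmonicity.
\end{description}
Throughout, $X$ is a Hadamard manifold. Then $U\ge0$, norms of Jacobi fields are convex, and $0\le U_r-U\le1/r$ by \eqref{var}. In particular $h$ is continuous.

\subsection{Step 1: Reduction to constant $h$}

Assume (a). By \eqref{var}, $\Theta(v,t)\le t^me^{h(v)t}$. Together with \eqref{gamma} this gives $\gamma=h$ and $h(-v)\le h(v)$, so $h$ is reversible. The truncated cones with any given vertex generate the cone topology. Hence $\gamma(v)$ depends only on $c_v(\infty)$. So $h$ is a continuous function on $X(\infty)$ that is invariant under all geodesic symmetries.

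Eberlein and Heber \cite{EH} proved that an irreducible Hadamard manifold is symmetric if $X(\infty)$ has a non-empty proper closed subset invariant under all geodesic symmetries. Condition (a) passes to the de Rham factors. So each irreducible factor is symmetric or has constant $h$. If $h\equiv0$, then $U=0$ and the metric is flat.

It remains to prove that a Hadamard manifold with constant $h>0$ has rank one and is harmonic. We assume constant $h>0$ from now on. Then $0\le U\le h$, so $-h^2\le K\le0$ by \eqref{theta}. By Proposition \ref{p:alg}(a), $X$ is analytic.

\subsection{Step 2: Rank one and uniform convexity}

The first proof is an infinitesimal version of the angle lemma of Ballmann, Brin and Spatzier \cite{BBS}.

\begin{lemma}
$X$ has rank one.
\end{lemma}

\begin{proof}
Since $X$ is analytic, the union $P_u$ of the geodesics parallel to $c_u$ is a complete totally geodesic submanifold of the form $N\times\R$ \cite[\S2]{BGS}. The set of $u$ for which $\dim\ker D(u)$ is minimal is open. On it, $T_{\pi(u)}P_u=\R u\oplus\ker D(u)$, and this space depends smoothly on $u$ \cite[\S2]{BBE}.

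Let $v\in S_pX$ be in this set, and suppose that $P=P_v=N\times\R$ has $\dim N\ge1$. Write $p=(p_0,0)$ and $v_q=-\nabla b_v(q)$. Given $a\in T_pX$ normal to $P$, choose a curve $q(\tau)$ with $\dot q(0)=a$. Let $Y$ be the normal variation field on $P$ of the smooth family $P_{v_{q(\tau)}}$, so that $Y(p)=a$.

The members of this family are totally geodesic. So $Y$ is a Jacobi field along every geodesic of $P$. They are also unions of gradient lines of $b_v$. So $Y$ is a stable Jacobi field along the lines $\{x\}\times\R$. For $x$ near $p_0$, the operators $U,S$ along these lines vanish on $TP$, and $D>0$ on the normal bundle of $P$. Lemma \ref{l:hyp}, applied to that bundle, gives $\delta,\rho,C>0$ with
$$|Y(x,t)|\le Ce^{-\rho t/2}\qquad\text{for }d(x,p_0)\le\delta,\ t\ge0 .$$
The Jacobi equation along the geodesics of $N\times\{t\}$ through $(p_0,t)$, with $\|R_u\|\le h^2$, extends this to
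$$|Y(x,t)|\le C'e^{-\rho t/2+h\,d(x,p_0)}\qquad\text{for all }x\in N,\ t\ge0 .$$

Fix a unit vector $e\in T_{p_0}N$ and let $w=\cos\theta\,v+\sin\theta\,e$. For small $\theta\ge0$, the field $Y$ is bounded along the ray $c_w$, hence stable. Thus
$$S(w)a=\cos\theta\,S(v)a+\sin\theta\,\nabla_eY .$$
The trace of $S(w)$ on $TP$ is a constant multiple of $\sin\theta$, because $P$ is a product. Summing over an orthonormal basis of normal vectors $a$, we obtain $-h=-h\cos\theta+\mathrm{const}\cdot\sin\theta$ for all small $\theta\ge0$. This contradicts $h>0$.
\end{proof}

Let $dv$ be the rotation invariant probability measure on $S_pX$, and $B_r=B(p,r)$. We identify $\partial B_r$ with $S_pX$ by $w\mapsto c_w(r)$, and denote its area element by $dA$. Put $\varepsilon_p=\Delta d_p-h$.

\begin{lemma}\label{l:unif}
There are $\kappa,A_0>0$ such that $U\ge\kappa$ on $SX$ and, uniformly in $p$,
$$0\le\varepsilon_p\le\frac{2m\kappa}{e^{2\kappa d_p}-1},\qquad e^{-hr}dA=A_0\big(1+O(e^{-2\kappa r})\big)\,dv\quad(r\ge1).$$
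\end{lemma}

\begin{proof}
As the curvature is bounded, there are harmonic charts of uniform size in which $g$ is bounded in $C^{1,\alpha}$ \cite{JK}. Since $\|\Hess b_v\|\le h$, suitable Busemann functions make the system \eqref{eik} uniformly invertible on a smaller ball of uniform size. A $C^{k,\alpha}$ bound for $g$ gives a $C^{k+2,\alpha}$ bound for these functions, by Schauder estimates for $\Delta b_v=h$. Then \eqref{eik} gives a $C^{k+1,\alpha}$ bound for $g$. Hence $\nabla R$ is bounded.

By \cite[Subsection 3.4]{KPP}, $\det D$ is a positive constant on a rank one asymptotically harmonic manifold with bounded $R$ and $\nabla R$. So Lemma \ref{l:hyp} gives $T$ with $\|S_v(T)\|\le1/2$ for all $v$. Convexity of $|S_v(t)a|$ yields $S\le-\kappa$ with $\kappa=1/(2T)$. Now \eqref{var} gives $0\le S-S_r\le2\kappa/(e^{2\kappa r}-1)$. Both estimates follow, the second one from \eqref{theta}.
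\end{proof}

\subsection{Step 3: Integrals over large spheres}

Fix $p\in X$. Put $L=-\Delta-h^2/4$ and $s=h/2+\sigma$ for $\sigma\in\mathbb C$. Then
$$(L+\sigma^2)e^{-sb_v}=0,\qquad (L+\sigma^2)e^{-sd_q}=s\,\varepsilon_q\,e^{-sd_q}.$$
The case $\sigma=0$ of the first equation shows that $L\ge0$ on $L^2(X)$. For a function $\chi$ on $S_pX\cong\partial B_r$ and $v\in S_pX$ define
$$P_r\chi(v)=\int_{\partial B_r}e^{-s(r+b_v)}\chi\,dA,\qquad Q_r\chi(v)=\int_{\partial B_r}e^{-s(r+b_v)}(1-\partial_rb_v)\chi\,dA .$$
For $u=e^{-sd_p}\eta$, Green's formula reads
\begin{equation}\label{green}
\int_{B_r}e^{-sb_v}(L+\sigma^2)u=s\,Q_r\eta(v)-P_r(\partial_r\eta)(v).
\end{equation}
We also need the following consequence of triangle comparison. For $w\in S_pX$ and $r>d(p,q)$,
\begin{equation}\label{comp}
0\le1-\partial_rd_q(c_w(r))\le d(p,q)^2/r^2,\qquad 0\le d_q(c_w(r))-r-b_w(q)\le d(p,q)^2/r .
\end{equation}
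Part (a) of the next lemma is known; compare \cite{CS,KP}.

\begin{lemma}\label{l:sphere}
\begin{itemize}
\item[(a)] $\int_{S_pX}e^{-hb_v(q)}dv=1$ for all $q\in X$.
\item[(b)] Let $\re s>h$. Then $P_r$ and $Q_r$ are bounded on $L^2(S_pX)$ and on $L^\infty(S_pX)$, uniformly in $r\ge1$. There is a number $a(s)$ such that $Q_r\chi\to a(s)\chi$ in $L^2$ as $r\to\infty$, for every $\chi\in L^2(S_pX)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The field $e^{-hd_q}\nabla d_q$ has non-negative divergence. So its fluxes through large spheres about $q$ and about $p$ have the same limit. By Lemma \ref{l:unif} and \eqref{comp}, these limits are $A_0$ and $A_0\int e^{-hb_v(q)}dv$.

(b) Let $M(r)=\int_{\partial B_r}e^{-h(r+b_v)}dA$. Since $e^{-hb_v}$ is harmonic, $M'=\int_{\partial B_r}\varepsilon_p\,e^{-h(r+b_v)}dA$. By Lemma \ref{l:unif}, $M$ is bounded uniformly in $p$ and $v$. Together with (a), this shows that the kernel $e^{-h(r+b_v(c_w(r)))}\Theta(w,r)$ has bounded integrals in $w$ and in $v$. As $r+b_v\ge0$ on $\partial B_r$, Schur's test gives the boundedness.

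By \eqref{green} with $\eta=1$, the functions $Q_r1$ converge uniformly to
$$a(s,v)=\int_X\varepsilon_p\,e^{-s(d_p+b_v)} .$$
The part of this integral outside $B_r$ is $O(e^{-2\kappa r})$. By convexity of $b_v$, we have $r+b_v(c_w(r))\ge r(1-\cos\angle(v,w))$. Since $\re s>h$, the kernel of $Q_r$ therefore concentrates at $w=v$. So $Q_r\chi\to a(s,\cdot)\chi$ uniformly for continuous $\chi$. It remains to show that $a(s,v)$ does not depend on $v\in SX$.

Apply \eqref{green} to $u=e^{-sd_q}$. By \eqref{comp}, $\eta(c_w(r))\to e^{-sb_w(q)}$ and $\partial_r\eta\to0$ uniformly in $w$. With $v_q=-\nabla b_v(q)$ we have $b_v=b_{v_q}+b_v(q)$, and the limit of \eqref{green} is $a(s,v_q)=a(s,v)$. So $a(s,v)$ depends only on $c_v(\infty)$.

Next, $a(s,\cdot)$ is uniformly continuous on $S_pX$, uniformly in $p$. This follows from the tail estimate, from \eqref{comp}, and from $d(c_v(t),c_w(t))\le\angle(v,w)\sinh(ht)/h$.

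Finally let $v,w\in S_pX$ with $w\ne-v$. The function $z(t)=\frac d{dt}b_w(c_{-v}(t))$ satisfies $z'\ge\kappa(1-z^2)$ and $z(0)>-1$, so $z(t)\to1$. This means that the angle between $c_v(\infty)$ and $c_w(\infty)$, seen from $c_v(-t)$, tends to zero. Hence $a(s,v)=a(s,w)$. By continuity this holds for $w=-v$ too.
\end{proof}

\subsection{Step 4: The Plancherel formula}

For compactly supported $f$ and $v\in S_pX$, let
$$\hat f(\sigma,v)=\int_Xf\,e^{-(h/2+\sigma)b_v}.$$

\begin{proposition}\label{p:planch}
There is a measure $\nu$ on $(0,\infty)$ such that, for all $f\in C_c^\infty(X)$,
$$\|f\|_{L^2}^2=\int_0^\infty\!\!\int_{S_pX}|\hat f(i\lambda,v)|^2\,dv\,d\nu(\lambda).$$
\end{proposition}

We prepare the proof with two lemmas.

\begin{lemma}\label{l:noeig}
$L$ has no eigenfunctions in $L^2(X)$.
\end{lemma}

\begin{proof}
Let $u\in L^2$ be real with $\Delta u=-\mu u$. Then $\int|\nabla u|^2=\mu\int u^2$. For a Busemann function $b$, the integrable field $2\langle\nabla u,\nabla b\rangle\nabla u-(|\nabla u|^2-\mu u^2)\nabla b$ has the integrable divergence
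$$2\Hess b(\nabla u,\nabla u)-h(|\nabla u|^2-\mu u^2).$$
Hence $\int\Hess b(\nabla u,\nabla u)=0$. By Lemma \ref{l:unif}, $\nabla u$ is proportional to $\nabla b$ for every $b$. So $u=0$.
\end{proof}

Let $f\in C_c^\infty(X)$ and $\sigma=\alpha+i\lambda$ with $\alpha>0$. Put $u=u_\sigma=(L+\sigma^2)^{-1}f$ and $\eta=e^{sd_p}u$. We write $\eta(r)$ for the restriction of $\eta$ to $\partial B_r\cong S_pX$, and $\eta'=\partial_r\eta$. Let $\|\cdot\|$ be the norm of $L^2(S_pX)$ and $\|\cdot\|_r$ that of $L^2(\partial B_r,e^{-hr}dA)$. They are uniformly equivalent for $r\ge1$.

\begin{lemma}\label{l:energy}
Given $f$ and $\Lambda$, there are $r_1$ and $C$ such that for all $\sigma$ with $\alpha>0$ and $|\sigma|\le\Lambda$,
$$\int_{r_1}^\infty e^{\kappa r}\|\nabla\eta\|_r^2\,dr\le CN^2,\qquad\text{where }N=N(\sigma)=\|u\|_{H^1(B_{r_1})}.$$
Consequently $\eta(r)$ has a limit $\eta_\infty\in L^2(S_pX)$. After enlarging $C$, we have $\|\eta_\infty\|\le CN$ and
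\begin{equation}\label{far}
\|\eta(r)-\eta_\infty\|\le CNe^{-\kappa r/2}\quad(r\ge r_1),\qquad \Big|\,2\alpha\|u\|_{L^2}^2-A_0\|\eta_\infty\|^2\Big|\le C\alpha N^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nabla_T$ and $\Delta_T$ be the gradient and Laplacian of $\partial B_r$. Outside the support of $f$,
$$\eta''+(\varepsilon_p-2\sigma)\eta'+\Delta_T\eta=s\varepsilon_p\eta .$$
Put $E(r)=\|\eta'\|_r^2-\|\nabla_T\eta\|_r^2$. The measure $e^{-hr}dA$ has logarithmic derivative $\varepsilon_p$. Differentiating, and integrating by parts on $\partial B_r$, we find
$$E'=\int_{\partial B_r}\Big(4\alpha|\eta'|^2+2\Hess d_p(\nabla_T\eta,\nabla_T\bar\eta)-\varepsilon_p|\nabla\eta|^2+2\re(s\varepsilon_p\eta\bar\eta')\Big)e^{-hr}dA .$$
Since $\Hess d_p\ge\kappa$ on $\partial B_r$, there is $C_1=C_1(\Lambda)$ with
$$E'\ge4\alpha\|\eta'\|_r^2+2\kappa\|\nabla_T\eta\|_r^2-C_1e^{-2\kappa r}\big(\|\nabla\eta\|_r^2+\|\eta\|_r^2\big).$$

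Let $r_1$ be large and $T>r_1$. Define a weight $\psi$ and a function $\beta$ by
$$\psi=e^{\kappa r},\ \ \beta=\kappa\quad(r\le T),\qquad\qquad \psi=e^{\kappa T-2\alpha(r-T)},\ \ \beta=2\alpha\quad(r>T).$$
Then
\begin{equation}\label{weight}
(\psi E)'\ge\beta\psi\|\nabla\eta\|_r^2-C_1\psi e^{-2\kappa r}\big(\|\nabla\eta\|_r^2+\|\eta\|_r^2\big).
\end{equation}
Because $u\in H^1(X)$, the function $\psi(\|\eta\|_r^2+\|\nabla\eta\|_r^2)$ is integrable. Choose $r_0\in[r_1-1,r_1]$ with $\|\eta\|_{r_0}^2+\|\nabla\eta\|_{r_0}^2\le C(r_1,\Lambda)N^2$. The weight $W=\psi e^{-2\kappa r}$ satisfies $W'\le-\kappa W$. An integration by parts therefore gives the Hardy inequality
$$\int_{r_0}^\infty W\|\eta(r)\|^2dr\le\frac2\kappa W(r_0)\|\eta(r_0)\|^2+\frac4{\kappa^2}\int_{r_0}^\infty W\|\eta'(r)\|^2dr .$$
Integrating \eqref{weight} over $[r_0,\infty)$ now yields
$$\int_{r_0}^\infty\big(\beta-C_2e^{-2\kappa r}\big)\psi\|\nabla\eta\|_r^2\,dr\le C'(r_1,\Lambda)N^2 ,$$
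where $C_2$ depends only on $X$ and $\Lambda$. Fix $r_1\ge2$ such that $f$ is supported in $B_{r_1-1}$ and $C_2e^{-2\kappa(r_1-1)}\le\kappa/2$. For large $T$ the integrand is non-negative on $[T,\infty)$. Letting $T\to\infty$ proves the first claim.

The bounds on $\eta_\infty$ and $\eta(r)-\eta_\infty$ follow by the Cauchy--Schwarz inequality. The last estimate follows from these, Lemma \ref{l:unif}, and $\|u\|_{L^2}^2=\int_0^\infty e^{-2\alpha r}\|\eta\|_r^2\,dr$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:planch}]
\emph{The limit $\eta_\infty$.} The function $N(\sigma)$ is locally bounded on $\{\alpha>0\}$. So $\eta_\infty$ is holomorphic in $\sigma$ there, by \eqref{far}. Let $\re s>h$. In \eqref{green}, let $r\to\infty$ along a sequence with $\|\eta'(r)\|\to0$. Lemma \ref{l:sphere} gives
$$\hat f(\sigma,\cdot)=s\,a(s)\,\eta_\infty .$$
For two functions $f_1,f_2$ it follows that $\hat f_1\otimes\eta_{2,\infty}=\eta_{1,\infty}\otimes\hat f_2$. By analytic continuation this holds for all $\alpha>0$. On a given bounded set of $\sigma$, a bump function $f_1$ supported close to $p$ has $\re\hat f_1$ bounded below by a positive constant. Hence there is a holomorphic function $\Gamma$ on $\{\alpha>0\}$, independent of $f$, with
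\begin{equation}\label{Gamma}
\eta_\infty=\Gamma(\sigma)\hat f(\sigma,\cdot).
\end{equation}

\emph{Bounds up to the imaginary axis.} Let $J\subset(0,\infty)$ be compact. We claim that $N(\sigma)$ is bounded for $\lambda\in J$ and $0<\alpha\le1$. Otherwise $N_j=N(\sigma_j)\to\infty$ for some $\sigma_j\to i\lambda$ with $\lambda\in J$. By Lemma \ref{l:energy} and elliptic estimates, a subsequence of $u_{\sigma_j}/N_j$ converges smoothly on compact sets. The limit $u_*$ is non-zero and satisfies $Lu_*=\lambda^2u_*$.

Now $2\alpha_j\lambda_j\|u_{\sigma_j}\|_{L^2}^2=\operatorname{Im}\int f\bar u_{\sigma_j}=O(N_j)$. So the second estimate in \eqref{far} gives $\|\eta_{j,\infty}\|/N_j\to0$. The first one then gives $\int_{\partial B_r}|u_*|^2dA\le Ce^{-\kappa r}$ for $r\ge r_1$. This contradicts Lemma \ref{l:noeig} and proves the claim.

By \eqref{Gamma}, applied to a bump function, $\Gamma$ is bounded on the same set of $\sigma$. So along some sequence $\alpha_j\to0$, the measures $\frac2\pi A_0\lambda^2|\Gamma(\alpha_j+i\lambda)|^2d\lambda$ converge vaguely to a measure $\nu$ on $(0,\infty)$.

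\emph{Conclusion.} For $\mu\ge0$, the measures
$$\frac{4\alpha\lambda^2\,d\lambda}{\pi\,|\mu^2+(\alpha+i\lambda)^2|^2}\qquad\text{on }(0,\infty)$$
have mass one and concentrate at $\mu$ as $\alpha\to0$. For $\chi\in C_c(0,\infty)$, the spectral theorem, \eqref{far} and \eqref{Gamma} therefore give
$$\langle\chi(\sqrt L)f,f\rangle=\lim_{\alpha\to0}\frac{4\alpha}\pi\int\chi(\lambda)\lambda^2\|u_{\alpha+i\lambda}\|_{L^2}^2\,d\lambda=\int\chi(\lambda)\|\hat f(i\lambda,\cdot)\|^2d\nu(\lambda).$$
Let $\chi$ increase to $1$. Since $0$ is not an eigenvalue of $L$, the left side tends to $\|f\|_{L^2}^2$.
\end{proof}

\subsection{Step 5: Harmonicity}

Proposition \ref{p:planch}, applied to bump functions of mass one in $B_{1/\Lambda}$, gives $\nu((0,\Lambda])=O(\Lambda^n)$ as $\Lambda\to\infty$. For $f\in C_c^\infty(X)$, the transform $\hat f(i\lambda,v)$ decays rapidly, because $\widehat{Lf}=\lambda^2\hat f$. So we can polarize the Plancherel formula and let one of the two functions tend to $\delta_p$. This yields
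\begin{equation}\label{inv}
f(p)=\int_0^\infty\!\!\int_{S_pX}\hat f(i\lambda,v)\,dv\,d\nu(\lambda).
\end{equation}

Fix $r>0$, and put $B=B_r$ and $V=\vol B$. Let $\tau$ be the image of the measure $e^{-hb_v(x)/2}\,dx\,dv$ on $B\times S_pX$ under $(x,v)\mapsto b_v(x)$. It is supported in $[-r,r]$. Define
$$F(\sigma)=\int\cosh(\sigma t)\,d\tau(t)=\frac12\int_{S_pX}\big(\widehat{1_B}(\sigma,v)+\widehat{1_B}(-\sigma,v)\big)dv .$$
Lemma \ref{l:sphere}(a) gives $F(h/2)=V$. We also have $F(i\lambda)=\re\int\widehat{1_B}(i\lambda,v)\,dv$. Approximating $1_B$ by test functions and using Proposition \ref{p:planch} with Fatou's lemma, we get
\begin{equation}\label{Fbound}
\int_0^\infty F(i\lambda)^2\,d\nu(\lambda)\le V .
\end{equation}

For $f\in C^\infty(X)$ let $f_t$ be the solution of $\partial_t^2f_t+Lf_t=0$ with $f_0=f$ and $\partial_tf_t|_{t=0}=0$. Put $\mathcal Tf=\int f_t\,d\tau(t)$. By finite propagation speed, $\mathcal T$ preserves $C_c^\infty(X)$, and $f\mapsto\mathcal Tf(p)$ is a distribution $k$ supported in $\bar B$. If $(L+\sigma^2)f=0$, then $f_t=\cosh(\sigma t)f$. Hence
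\begin{equation}\label{eigen}
\langle k,f\rangle=F(\sigma)f(p)\qquad\text{whenever }(L+\sigma^2)f=0 .
\end{equation}
In particular $\langle k,1\rangle=F(h/2)=V$.

The operator $\mathcal T$ is symmetric, so $\widehat{\mathcal Tf}=F\hat f$ for $f\in C_c^\infty(X)$. By \eqref{inv}, \eqref{Fbound} and Proposition \ref{p:planch},
$$|\langle k,f\rangle|=\Big|\int_0^\infty\!\!\int_{S_pX}F(i\lambda)\hat f(i\lambda,v)\,dv\,d\nu(\lambda)\Big|\le\sqrt V\,\|f\|_{L^2}.$$
Thus $k\in L^2(B)$ with $\int_Bk^2\le V$ and $\int_Bk=V$. It follows that $\int_B(k-1)^2\le0$, that is, $k=1_B$.

Now \eqref{eigen} shows that $\int_{B_r}e^{-sb_v}$ does not depend on $v\in S_pX$. This holds for all $r$, so the same is true of $\int_{\partial B_r}e^{-s(r+b_v)}dA$. On $\partial B_r$, the function $r+b_v\ge0$ vanishes only at $c_v(r)$. Its Hessian there is $U(w)-S_r(w)$ with $w=-\phi^rv$. By \eqref{theta}, this Hessian has determinant $e^{hr}/\Theta(v,r)$. Laplace's method gives
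$$\lim_{s\to+\infty}\Big(\frac s{2\pi}\Big)^{m/2}\int_{\partial B_r}e^{-s(r+b_v)}dA=\big(e^{-hr}\Theta(v,r)\big)^{1/2}.$$
So $\Theta(v,r)$ depends only on $r$ and on the footpoint of $v$, which was arbitrary. Since $\Theta(v,r)=\Theta(-\phi^rv,r)$, it takes the same value at footpoints at distance $r$. Any two points are joined by a chain of such steps. Hence $X$ is harmonic, and Theorem \ref{t:hadamard} is proved. \qed

\end{document}
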